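\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title{\bf A sharp reverse Busemann intersection inequality in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the intersection body of a symmetric convex body $K\subseteq\R^3$ has volume at least $(6+\pi^2/8)|K|^2$, with equality exactly for parallelepipeds. This settles the problem of reversing the Busemann intersection inequality in the first dimension where it is not trivial. As a consequence, among three-dimensional symmetric convex bodies, parallelepipeds are asymptotically the least likely to produce three random points with a small determinant. Finally, we extend the inequality to every dimension, for an invariant defined by random triangles in planar sections.
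\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^n$, $n\geq 2$, which is symmetric (i.e. $K=-K$). The intersection body $IK$, introduced by Lutwak \cite{Lu1}, is the star body whose radial function in the direction $u\in S^{n-1}$ equals $|K\cap u^{\perp}|$. Here and below, $|\cdot|$ denotes volume in the appropriate dimension. Thus,
\begin{equation}\label{eq-IK}
|IK|=\frac1n\int_{S^{n-1}}|K\cap u^{\perp}|^n\,du .
\end{equation}
The ratio $|IK|/|K|^{n-1}$ does not change under invertible linear maps. Its largest value was found by Busemann. We write $\omega_k$ for the volume of the Euclidean unit ball of $\R^k$.

\begin{oldtheorem}[The Busemann intersection inequality \cite{Bu}]\label{thm-Busemann}
If $K$ is a symmetric convex body in $\R^n$, then
$$|IK|\leq \frac{\omega_{n-1}^n}{\omega_n^{n-2}}\,|K|^{n-1}.$$
For $n\geq3$, equality holds if and only if $K$ is an ellipsoid.
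\end{oldtheorem}

The analogous result for sections of any dimension is also known; see Grinberg \cite{Gr}. The opposite extremal question is a classical one. We refer to \cite[Chapter 9]{Ga}, \cite{Lu2} and \cite{MP} for background.

\begin{problem}[The reverse Busemann intersection inequality]\label{problem}
Find the minimum of $|IK|/|K|^{n-1}$ over all symmetric convex bodies in $\R^n$, and the bodies that attain it.
\end{problem}

In the plane, $IK$ is a rotation of $2K$, so the ratio always equals 4. For large $n$, the question is a form of the slicing problem (see Milman and Pajor \cite{MP}). It follows from the solution of the latter by Klartag and Lehec \cite{KL} that the minimum is at least $c^n$ times the maximum, where $c>0$ is an absolute constant. To our knowledge, the exact minimum has not been determined for any $n\geq3$.

More is known about the corresponding questions for projections and polar bodies. Zhang \cite{Zh} found the sharp reverse form of the Petty projection inequality for general convex bodies, and Li and Huang \cite{LH} recently found it for symmetric ones. The symmetric Mahler conjecture was proved in dimension three by Iriyeh and Shibata \cite{IS}, and a proof in all dimensions is presented in \cite{OA}. Parallelotopes are extremal in both symmetric problems. None of these results is used here.

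Our main goal is to solve Problem \ref{problem} for $n=3$. In Section 5 we prove (see Theorem \ref{thm-main}) that every symmetric convex body in $\R^3$ satisfies
$$|IK|\geq\Big(6+\frac{\pi^2}{8}\Big)|K|^2 ,$$
and that parallelepipeds are the only equality cases. Combined with Theorem \ref{thm-Busemann}, this shows that $|IK|/|K|^2$ lies between $6+\pi^2/8=7.233\ldots$ and $3\pi^2/4=7.402\ldots$, and that both values are attained.

The proof has two steps. In Section 3 we write $|IK|/|K|^2$ as an integral, over $(\alpha,\beta)\in\R^2$, of the probability that $\alpha X+\beta Y\in K$, where $X,Y$ are independent and uniform in $K$. This comes from the Blaschke--Petkantschin formula. Representations of $|IK|$ through the linear dependence of $n$ points were used by E. Milman, Shabelman and Yehudayoff \cite{MSY}; see also \cite{APPS} for a related probabilistic approach to upper bounds.

In Section 4 we bound each of these probabilities from below by its value for the cube. Sharp upper bounds come from the Riesz rearrangement inequality (compare \cite{ABV}). For the lower bound we apply the Brunn--Minkowski inequality on fibers, as in the proofs of the rearrangement inequalities of Rogers \cite{Ro} and Brascamp, Lieb and Luttinger \cite{BLL}. The body $K$ stays fixed, however. What is partially symmetrized is the planar polygon that describes the three constraints.

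Finally, in Section 6 we obtain a sharp inequality in every dimension $n\geq3$, which reduces to the main theorem for $n=3$. We do not solve Problem \ref{problem} for $n\geq4$; see Remark \ref{rem-higher}.

\section{Preliminaries}

We collect the standard facts that will be used. Proofs can be found in \cite{Ga}, \cite{Sch} and \cite{SW}. Throughout, $K$ is a symmetric convex body in $\R^n$ and $h_K$ is its support function.

If $G\subseteq\R^n$ is compact and convex and $\theta\in[0,1]$, the Brunn--Minkowski inequality, applied to $G$ and $-G$, gives
\begin{equation}\label{eq-BM}
|\theta G+(1-\theta)(-G)|\geq |G| .
\end{equation}
For $u\in S^{n-1}$, the parallel section function
$$A_u(t)=|K\cap\{x\ |\ x\cdot u=t\}|$$
is even, upper semicontinuous, continuous at $0$ and non-increasing on $[0,\infty)$.

The surface area measure $S_K$ satisfies
\begin{equation}\label{eq-volume}
\int_{S^{n-1}}h_K\,dS_K=n|K|,\qquad S_K(\{u\})=A_u(h_K(u)).
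\end{equation}
If $S_K$ is concentrated on a finite set, then $K$ is a polytope whose facet normals belong to this set.

Let $y\neq0$ and $\varepsilon>0$. A chord of $K$ that is parallel to $y$ and has length $\ell$ loses length $\min\{\ell,\varepsilon\|y\|_2\}$ when it is intersected with $K-\varepsilon y$. Therefore, by Fubini's theorem and Cauchy's projection formula,
\begin{equation}\label{eq-covariogram}
\frac{|K|-|K\cap(K-\varepsilon y)|}{\varepsilon}\ \nearrow\ \frac12\int_{S^{n-1}}|u\cdot y|\,dS_K(u),\qquad\textnormal{as }\varepsilon\searrow0 .
\end{equation}

We denote by $\G_{n,2}$ the Grassmannian of two-dimensional subspaces of $\R^n$, by $dF$ its Haar probability measure, and by $|x\wedge y|$ the area of the parallelogram spanned by $x$ and $y$.

\begin{oldtheorem}[The Blaschke--Petkantschin formula {\cite[Theorem 7.2.1]{SW}}]\label{thm-BP}
Let $n\geq3$ and let $f\geq0$ be a Borel function on $\R^n\times\R^n$. Then,
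$$\int_{\R^n}\int_{\R^n}f(x,y)\,dx\,dy=b_n\int_{\G_{n,2}}\int_F\int_Ff(x,y)\,|x\wedge y|^{n-2}\,dx\,dy\,dF ,$$
where $b_n=n(n-1)\omega_n\omega_{n-1}/(4\pi)$. In particular, $b_3=2\pi$.
\end{oldtheorem}

For $\alpha,\beta\in\R$, set
$$p_K(\alpha,\beta)=\frac{\big|\{(x,y)\in K\times K\ |\ \alpha x+\beta y\in K\}\big|}{|K|^2}=\Prob(\alpha X+\beta Y\in K),$$
where $X,Y$ are independent and uniform in $K$. The function $p_K$ is even in each variable, and it does not change if $K$ is replaced by an invertible linear image. It is continuous by dominated convergence, since $\Prob(\alpha X+\beta Y\in\partial K)=0$ for all $\alpha,\beta$.

We write $p=p_{[-1,1]}$ for the one-dimensional case. The coordinates of a uniform point of the cube are independent, so
\begin{equation}\label{eq-parallelotope}
p_K=p^n\quad\textnormal{whenever $K$ is a symmetric parallelotope in $\R^n$.}
\end{equation}

\section{Reduction to random linear combinations}

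If $x,y$ form a basis of a plane $F$ and $z\in F$, we define $\alpha=\alpha(x,y,z)$ and $\beta=\beta(x,y,z)$ by $z=\alpha x+\beta y$.

\begin{proposition}\label{prop-reduction}
Let $n\geq3$, let $K$ be a symmetric convex body in $\R^n$ and let $w\geq0$ be a Borel function on $\R^2$. Then,
$$\int_{\G_{n,2}}\int_{(K\cap F)^3}|x\wedge y|^{n-3}\,w(\alpha,\beta)\,dx\,dy\,dz\,dF=\frac{|K|^2}{b_n}\int_{\R^2}w(\alpha,\beta)\,p_K(\alpha,\beta)\,d\alpha\,d\beta .$$
\end{proposition}

\noindent Proof. Fix $F$ and linearly independent $x,y\in K\cap F$; dependent pairs form a null set. The map $(\alpha,\beta)\mapsto z=\alpha x+\beta y$ from $\R^2$ onto $F$ has Jacobian $|x\wedge y|$. By Tonelli's theorem, the left hand side equals
$$\int_{\R^2}w(\alpha,\beta)\bigg[\int_{\G_{n,2}}\int_F\int_F\mathbf 1_K(x)\mathbf 1_K(y)\mathbf 1_K(\alpha x+\beta y)\,|x\wedge y|^{n-2}\,dx\,dy\,dF\bigg]d\alpha\,d\beta .$$
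By Theorem \ref{thm-BP}, the expression in brackets is $|K|^2p_K(\alpha,\beta)/b_n$. $\Box$

\begin{corollary}\label{cor-formula}
If $K$ is a symmetric convex body in $\R^3$, then
$$|IK|=\frac23\,|K|^2\int_{\R^2}p_K(\alpha,\beta)\,d\alpha\,d\beta .$$
\end{corollary}

\noindent Proof. By (\ref{eq-IK}),
\begin{equation}\label{eq-IK3}
|IK|=\frac{4\pi}{3}\int_{\G_{3,2}}|K\cap F|^3\,dF .
\end{equation}
Now use Proposition \ref{prop-reduction} with $n=3$ and $w=1$. $\Box$

\section{Comparison with the cube}

This section is devoted to the following pointwise estimate, which is valid in every dimension.

\begin{theorem}\label{thm-comparison}
Let $K$ be a symmetric convex body in $\R^n$. Then,
$$p_K(\alpha,\beta)\geq p(\alpha,\beta)^n\qquad\textnormal{for all }\alpha,\beta\in\R .$$
If $K$ is not a parallelotope, then the inequality is strict on a non-empty open subset of $\R^2$.
\end{theorem}

It will be convenient to treat the three constraints on an equal footing. For $a,b,c>0$, set
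$$T_K(a,b,c)=\big|\{(x,y)\in aK\times bK\ |\ x+y\in cK\}\big| ,\qquad T=T_{[-1,1]} .$$
The maps $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(x,-x-y)$ preserve volume and $K=-K$. Hence $T_K$ is a symmetric function of $a,b,c$. Also, for $\alpha,\beta>0$,
\begin{equation}\label{eq-pT}
p_K(\alpha,\beta)=\frac{T_K(\alpha,\beta,1)}{(\alpha\beta)^n|K|^2},\qquad p(\alpha,\beta)=\frac{T(\alpha,\beta,1)}{4\alpha\beta}.
\end{equation}
If $|a-b|\leq c\leq a+b$, the planar set that defines $T$ is the rectangle $[-a,a]\times[-b,b]$ with two isosceles right triangles removed, each with legs of length $a+b-c$. Thus,
\begin{equation}\label{eq-hexagon}
T(a,b,c)=4ab-(a+b-c)^2,\qquad |a-b|\leq c\leq a+b .
\end{equation}

We need two lemmas. The first gives the inequality and the second handles equality.

\begin{lemma}\label{lemma-fibers}
For every symmetric convex body $K$ in $\R^n$ and all $a,b,c>0$,
$$T_K(a,b,c)\geq\Big(\frac{T(a,b,c)}{4}\Big)^n|K|^2 .$$
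\end{lemma}

\noindent Proof. If $c\geq a+b$, the constraint $x+y\in cK$ follows from the other two, and both sides equal $(ab)^n|K|^2$. By symmetry in $a,b,c$, we may therefore assume that all three triangle inequalities hold strictly. Then there are $\lambda,\mu,\nu>0$ such that
$$a=\lambda+\nu,\qquad b=\mu+\nu,\qquad c=\lambda+\mu ,$$
and (\ref{eq-hexagon}) becomes
\begin{equation}\label{eq-hexagon2}
T(a,b,c)=4(\lambda\mu+\mu\nu+\nu\lambda).
\end{equation}

Make the change of variables $x=z+\lambda s$, $y=-z+\mu s$, where $z,s\in\R^n$. Its Jacobian is $(\lambda+\mu)^n$, and $x+y=cs$. Since $K=-K$, we get
$$T_K(a,b,c)=(\lambda+\mu)^n\int_{\R^n}|H_z|\,dz ,$$
where
$$H_z=\big\{s\in K\ \big|\ z+\lambda s\in(\lambda+\nu)K,\ \ z-\mu s\in(\mu+\nu)K\big\}.$$
Set
$$\theta=\frac{\mu}{\lambda+\mu},\qquad\kappa=\frac{\lambda\mu}{\lambda+\mu},\qquad G_z=\big\{s\in K\ \big|\ z+\kappa s\in(\kappa+\nu)K\big\}.$$
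Observe that $G_z$ is compact and convex, that $\lambda\theta=\mu(1-\theta)=\kappa$, and that $\kappa<\min\{\lambda,\mu\}$. We claim that
\begin{equation}\label{eq-inclusion}
\theta G_z+(1-\theta)(-G_z)\subseteq H_z .
\end{equation}
Let $s_1,s_2\in G_z$ and $s=\theta s_1-(1-\theta)s_2$. Since $K$ is symmetric and convex, $s\in K$. Moreover,
\begin{align*}
z+\lambda s&=(z+\kappa s_1)-(\lambda-\kappa)s_2\ \in\ (\kappa+\nu)K+(\lambda-\kappa)K=(\lambda+\nu)K,\\
z-\mu s&=(z+\kappa s_2)-(\mu-\kappa)s_1\ \in\ (\kappa+\nu)K+(\mu-\kappa)K=(\mu+\nu)K .
\end{align*}
This proves (\ref{eq-inclusion}). By (\ref{eq-BM}), it follows that $|H_z|\geq|G_z|$ for every $z$. (This is trivial if $G_z$ is empty.)

For a fixed $s\in K$, the points $z$ with $s\in G_z$ form a translate of $(\kappa+\nu)K$. Hence,
$$\int_{\R^n}|G_z|\,dz=(\kappa+\nu)^n|K|^2 .$$
Consequently,
$$T_K(a,b,c)\geq\big[(\lambda+\mu)(\kappa+\nu)\big]^n|K|^2=(\lambda\mu+\mu\nu+\nu\lambda)^n|K|^2 ,$$
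and (\ref{eq-hexagon2}) completes the proof. $\Box$

\begin{lemma}\label{lemma-equality}
Let $K$ be a symmetric convex body in $\R^n$. If $p_K(1,\varepsilon)=p(1,\varepsilon)^n$ for all $\varepsilon\in(0,1)$, then $K$ is a parallelotope.
\end{lemma}

\noindent Proof. By (\ref{eq-pT}) and (\ref{eq-hexagon}), $p(1,\varepsilon)=1-\varepsilon/4$. So the assumption and (\ref{eq-volume}) give
$$\lim_{\varepsilon\to0^+}\frac{1-p_K(1,\varepsilon)}{\varepsilon}=\frac n4=\frac1{4|K|}\int_{S^{n-1}}h_K\,dS_K .$$
On the other hand,
$$p_K(1,\varepsilon)=\frac1{|K|^2}\int_K|K\cap(K-\varepsilon y)|\,dy .$$
By (\ref{eq-covariogram}) and monotone convergence, the same limit equals
$$\frac1{2|K|^2}\int_{S^{n-1}}\int_K|u\cdot y|\,dy\,dS_K(u).$$
Comparing the two expressions, we obtain
\begin{equation}\label{eq-deficit}
\int_{S^{n-1}}D(u)\,dS_K(u)=0,\qquad\textnormal{where}\quad D(u)=\frac{h_K(u)|K|}{2}-\int_K|u\cdot y|\,dy .
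\end{equation}

Fix $u$ and write $h=h_K(u)$. Since $A_u$ is even and non-increasing on $[0,h]$,
$$D(u)=2\int_0^h\Big(\frac h2-t\Big)A_u(t)\,dt=2\int_0^{h/2}\Big(\frac h2-t\Big)\big(A_u(t)-A_u(h-t)\big)\,dt\geq0 .$$
By (\ref{eq-deficit}), $S_K$ is therefore concentrated on the symmetric set $E=\{u\ |\ D(u)=0\}$.

Let $u\in E$. Then $A_u(t)=A_u(h-t)$ for almost all $t\in(0,h/2)$. By monotonicity, $A_u$ is constant on $(0,h)$, and the constant must be $|K|/(2h)$. Upper semicontinuity yields $A_u(h)\geq|K|/(2h)$, that is,
$$h_K(u)\,S_K(\{u\})\geq\frac{|K|}{2}\qquad\textnormal{for all }u\in E .$$
By (\ref{eq-volume}), $E$ has at most $2n$ elements. Thus $K$ is a symmetric polytope with at most $2n$ facets, i.e. an intersection of at most $n$ symmetric slabs. Since $K$ is bounded, there are exactly $n$ slabs and their normals are linearly independent. Hence $K$ is a parallelotope. $\Box$

\bigskip
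\noindent Proof of Theorem \ref{thm-comparison}:\\
For $\alpha,\beta>0$, the inequality follows from Lemma \ref{lemma-fibers} and (\ref{eq-pT}). It extends to all of $\R^2$, because both sides are continuous and even in each variable. If $K$ is not a parallelotope, Lemma \ref{lemma-equality} provides a point $(1,\varepsilon)$ at which the inequality is strict. By continuity, it is strict in a neighborhood of this point. $\Box$

\section{The reverse Busemann inequality in dimension three}

We can now state the solution of Problem \ref{problem} for $n=3$.

\begin{theorem}\label{thm-main}
Let $K$ be a symmetric convex body in $\R^3$. Then,
$$|IK|\geq\Big(6+\frac{\pi^2}{8}\Big)|K|^2 ,$$
with equality if and only if $K$ is a parallelepiped.
\end{theorem}

The symmetric version of Sylvester's problem (see Meckes \cite{Me}) asks which bodies make the volume spanned by random points largest. Theorem \ref{thm-main} identifies the extremal bodies in $\R^3$ for the lower tail of this volume.

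\begin{corollary}\label{cor-determinant}
Let $X,Y,Z$ be independent and uniform in a symmetric convex body $K\subseteq\R^3$. Then,
$$\lim_{t\to0^+}\frac{\Prob\big(|\det(X,Y,Z)|\leq t|K|\big)}{t}\geq18+\frac{3\pi^2}{8},$$
with equality if and only if $K$ is a parallelepiped.
\end{corollary}

\noindent Proof. Let $x,y\in K$ be linearly independent and let $u$ be a unit normal to their span. Then $|\det(x,y,Z)|=|x\wedge y|\,|u\cdot Z|$, so
$$\frac{\Prob\big(|\det(x,y,Z)|\leq t|K|\big)}{t}=\frac{2}{t|K|}\int_0^{t|K|/|x\wedge y|}A_u(r)\,dr\ \nearrow\ \frac{2|K\cap u^{\perp}|}{|x\wedge y|},\qquad\textnormal{as }t\searrow0 .$$
Average over $x,y\in K$. By monotone convergence, Theorem \ref{thm-BP} and (\ref{eq-IK3}), the limit in the statement exists and equals
$$\frac{4\pi}{|K|^2}\int_{\G_{3,2}}|K\cap F|^3\,dF=\frac{3|IK|}{|K|^2}.$$
It remains to apply Theorem \ref{thm-main}. $\Box$

\bigskip
The only ingredient of Theorem \ref{thm-main} that is still missing is the value of the constant.

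\begin{lemma}\label{lemma-constant}
We have
$$\int_{\R^2}p(\alpha,\beta)^3\,d\alpha\,d\beta=9+\frac{3\pi^2}{16}.$$
\end{lemma}

\noindent Proof. Split the positive quadrant into three regions, according to which of $1,\alpha,\beta$ is the largest. The first region is the unit square. The substitution $(\alpha',\beta')=(1/\alpha,\beta/\alpha)$ maps the second region onto the unit square, with $d\alpha'\,d\beta'=\alpha^{-3}d\alpha\,d\beta$. Since $T$ is symmetric and homogeneous of degree 2, (\ref{eq-pT}) gives $p(\alpha',\beta')=\alpha\,p(\alpha,\beta)$. Thus the first two regions contribute equally to the integral of $p^3$, and by symmetry so does the third. Taking the four quadrants into account,
$$\int_{\R^2}p^3=12\int_{[0,1]^2}p^3 .$$

On the unit square, $p=1$ if $\alpha+\beta\leq1$. Otherwise, by (\ref{eq-hexagon}),
$$p(\alpha,\beta)=1-\frac{(\alpha+\beta-1)^2}{4\alpha\beta}.$$
Expanding the third power and putting $x=1-\alpha$, we find
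\begin{equation}\label{eq-J}
\int_{[0,1]^2}p^3=1-\frac34J_1+\frac3{16}J_2-\frac1{64}J_3 ,
\end{equation}
where
$$J_k=\int_0^1\frac{R_k(x)}{(1-x)^k}\,dx,\qquad R_k(x)=\int_x^1\frac{(\beta-x)^{2k}}{\beta^k}\,d\beta .$$
Termwise integration gives
\begin{align*}
R_1(x)&=\tfrac12-2x+\tfrac32x^2-x^2\log x,\\
R_2(x)&=\tfrac13-2x+6x^2-\tfrac{10}3x^3-x^4+4x^3\log x,\\
R_3(x)&=\tfrac14-2x+\tfrac{15}2x^2-20x^3+\tfrac{35}4x^4+6x^5-\tfrac12x^6-15x^4\log x .
\end{align*}
The function $R_k$ is analytic at $x=1$ and vanishes there to order $2k+1$. So integration by parts produces no boundary terms at $1$, and
$$J_2=-R_2(0)-\int_0^1\frac{R_2'(x)}{1-x}\,dx,\qquad J_3=\frac{R_3'(0)-R_3(0)}{2}+\frac12\int_0^1\frac{R_3''(x)}{1-x}\,dx .$$
Here $R_2(0)=\frac13$, $R_3(0)=\frac14$, $R_3'(0)=-2$, and
\begin{align*}
R_2'(x)&=-2+12x-6x^2-4x^3+12x^2\log x,\\
R_3''(x)&=15-120x+120x^3-15x^4-180x^2\log x .
\end{align*}
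Each of $R_1$, $R_2'$, $R_3''$ is a linear combination of $x^2\log x$ and the functions $1-x^j$, $j\geq1$. Using
$$\int_0^1\frac{1-x^j}{1-x}\,dx=\sum_{i=1}^j\frac1i,\qquad\int_0^1\frac{x^2\log x}{1-x}\,dx=\frac54-\frac{\pi^2}{6},$$
we obtain
$$\int_0^1\frac{R_1}{1-x}\,dx=\frac{\pi^2}6-\frac32,\qquad\int_0^1\frac{R_2'}{1-x}\,dx=\frac{58}3-2\pi^2,\qquad\int_0^1\frac{R_3''}{1-x}\,dx=30\pi^2-\frac{1175}4 .$$
Therefore,
$$J_1=\frac{\pi^2}{6}-\frac32,\qquad J_2=2\pi^2-\frac{59}{3},\qquad J_3=15\pi^2-148 .$$
By (\ref{eq-J}), the integral of $p^3$ over the unit square is $\frac34+\frac{\pi^2}{64}$. Multiplying by 12 proves the lemma. $\Box$

\bigskip
\noindent Proof of Theorem \ref{thm-main}:\\
By Corollary \ref{cor-formula}, Theorem \ref{thm-comparison} and Lemma \ref{lemma-constant},
$$\frac{|IK|}{|K|^2}=\frac23\int_{\R^2}p_K\geq\frac23\int_{\R^2}p^3=6+\frac{\pi^2}{8}.$$
If $K$ is a parallelepiped, equality holds by (\ref{eq-parallelotope}). If it is not, then $p_K>p^3$ on a set of positive measure, so the inequality is strict. $\Box$

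\section{Random triangles in planar sections}

For $n\geq3$ and a symmetric convex body $K$ in $\R^n$, define
$$\Theta(K)=\int_{\G_{n,2}}\int_{(K\cap F)^3}\big|\textnormal{conv}\{x,y,z\}\big|^{n-3}\,dx\,dy\,dz\,dF .$$
Upper bounds for related integrals of random simplices were studied by Dann, Paouris and Pivovarov \cite{DPP}. For $n=3$, (\ref{eq-IK3}) shows that $\Theta(K)=\frac3{4\pi}|IK|$. The next result therefore extends Theorem \ref{thm-main} to all dimensions.

\begin{theorem}\label{thm-triangles}
Let $n\geq3$ and let $K$ be a symmetric convex body in $\R^n$. The ratio $\Theta(K)/|K|^2$ is invariant under invertible linear maps, and
$$\frac{\Theta(K)}{|K|^2}\geq\frac{1}{2^{n-3}b_n}\int_{\R^2}|1-\alpha-\beta|^{n-3}\,p(\alpha,\beta)^n\,d\alpha\,d\beta ,$$
with equality if and only if $K$ is a parallelotope.
\end{theorem}

\noindent Proof. If $z=\alpha x+\beta y$, then $(y-x)\wedge(z-x)=(1-\alpha-\beta)\,x\wedge y$. So the triangle with vertices $x,y,z$ has area $\frac12|1-\alpha-\beta|\,|x\wedge y|$, and Proposition \ref{prop-reduction} gives
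$$\frac{\Theta(K)}{|K|^2}=\frac{1}{2^{n-3}b_n}\int_{\R^2}|1-\alpha-\beta|^{n-3}\,p_K(\alpha,\beta)\,d\alpha\,d\beta .$$
The linear invariance follows from that of $p_K$. The integral is finite, because $\Theta(K)$ is, and its weight is positive almost everywhere. The remaining assertions now follow from Theorem \ref{thm-comparison} and (\ref{eq-parallelotope}). $\Box$

\begin{remark}\label{rem-higher}
In $\R^n$, the argument of Section 3 expresses $|IK|/|K|^{n-1}$ as a constant multiple of
$$\int_{\R^{n-1}}\Prob(\alpha_1X_1+\dots+\alpha_{n-1}X_{n-1}\in K)\,d\alpha ,$$
where the $X_i$ are independent and uniform in $K$. Hence a version of Theorem \ref{thm-comparison} with $n-1$ summands would show that parallelotopes solve Problem \ref{problem} in $\R^n$. Our proof does not provide such a version for $n\geq4$, since the inclusion (\ref{eq-inclusion}) is specific to three constraints.
\end{remark}

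\begin{thebibliography}{99}

\bibitem{APPS} R. Adamczak, G. Paouris, P. Pivovarov and P. Simanjuntak, From intersection bodies to dual centroid bodies: a stochastic approach to isoperimetry, preprint, 2022.

\bibitem{ABV} J. Arias-de-Reyna, K. Ball and R. Villa, Concentration of the distances in finite dimensional normed spaces, Mathematika 45 (1998), 245--252.

\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, A general rearrangement inequality for multiple integrals, J. Funct. Anal. 17 (1974), 227--237.

\bibitem{Bu} H. Busemann, Volume in terms of concurrent cross-sections, Pacific J. Math. 3 (1953), 1--12.

\bibitem{DPP} S. Dann, G. Paouris and P. Pivovarov, Bounding marginal densities via affine isoperimetry, Proc. London Math. Soc. 113 (2016), 140--162.

\bibitem{Ga} R. J. Gardner, Geometric Tomography, second edition, Cambridge University Press, 2006.

\bibitem{Gr} E. L. Grinberg, Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies, Math. Ann. 291 (1991), 75--86.

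\bibitem{IS} H. Iriyeh and M. Shibata, Symmetric Mahler's conjecture for the volume product in the 3-dimensional case, Duke Math. J. 169 (2020), 1077--1134.

\bibitem{KL} B. Klartag and J. Lehec, Affirmative resolution of Bourgain's slicing problem using Guan's bound, Geom. Funct. Anal. 35 (2025).

\bibitem{LH} A.-J. Li and Q. Huang, A sharp Zhang projection inequality for centrally symmetric convex bodies, arXiv:2612.00606.

\bibitem{Lu1} E. Lutwak, Intersection bodies and dual mixed volumes, Adv. Math. 71 (1988), 232--261.

\bibitem{Lu2} E. Lutwak, Selected affine isoperimetric inequalities, in: Handbook of Convex Geometry, North-Holland, 1993, 151--176.

\bibitem{Me} M. W. Meckes, Sylvester's problem for symmetric convex bodies and related problems, Monatsh. Math. 145 (2005), 307--319.

\bibitem{MSY} E. Milman, S. Shabelman and A. Yehudayoff, Fixed and periodic points of the intersection body operator, Invent. Math. 241 (2025).

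\bibitem{MP} V. D. Milman and A. Pajor, Isotropic position and inertia ellipsoids and zonoids of the unit ball of a normed $n$-dimensional space, Lecture Notes in Math. 1376, Springer, 1989, 64--104.

\bibitem{OA} OpenAI, Symplectic balls in symmetric polar products, preprint, September 2026, github.com/openai/math.

\bibitem{Ro} C. A. Rogers, A single integral inequality, J. London Math. Soc. 32 (1957), 102--108.

\bibitem{Sch} R. Schneider, Convex Bodies: The Brunn--Minkowski Theory, second edition, Cambridge University Press, 2014.

\bibitem{SW} R. Schneider and W. Weil, Stochastic and Integral Geometry, Springer, 2008.

\bibitem{Zh} G. Zhang, Restricted chord projection and affine inequalities, Geom. Dedicata 39 (1991), 213--222.

\end{thebibliography}

\end{document}
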